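\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Congruences between elliptic curves with integral $j$-invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an integer $N_0$ such that elliptic curves over $\Q$ with integral $j$-invariants and isomorphic $N_0$-torsion are isogenous. For curves with nonzero integral $j$-invariants whose invariants $c_6$ have the same sign, we obtain this conclusion at every sufficiently large level. These are unconditional cases of the Frey--Mazur conjecture. The proofs use Pad\'e approximants to $(1+x)^m$ and a form of Runge's method at a pair of cusps.
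\end{abstract}

\maketitle

\section{Introduction}

Let $N$ be a positive integer. Two elliptic curves $E$ and $E'$ over a number field $K$ are called \emph{$N$-congruent} if $E[N]$ and $E'[N]$ are isomorphic as $\Gal(\overline K/K)$-modules. By a theorem of Faltings \cite{Fa}, curves that are $N$-congruent for every $N$ are isogenous over $K$. The Frey--Mazur conjecture, which grew out of a question in \cite{Ma} (see also Darmon \cite{Da}), asserts that one congruence is enough, provided that $N$ exceeds a constant independent of the curves. Over $\Q$ this constant cannot be very small: there are non-isogenous congruent pairs for $N=17$ (see Fisher \cite{Fi}) and for $N=48$ (Frengley \cite{Fr}). On the other hand, Cremona and Freitas \cite{CF} found none of prime level $N\geq 19$ among curves of conductor up to $500000$.

Little has been proved in the direction of the conjecture. The bounds for $N$ that come from modularity \cite{KO} or from isogeny estimates \cite{MW} grow with the conductors or the heights of the curves, and it is not known whether any single level works for all curves over $\Q$; a recent account may be found in Studnia \cite{St}. Over function fields, analogues of the conjecture have been established by Bakker and Tsimerman \cite{BT} and by Sajadi \cite{Sa}. Over number fields, the uniform result closest to ours is the open image theorem of Cadoret and Tamagawa \cite{CT}, which supplies a suitable level when the point $(j(E),j(E'))$ is confined to a fixed algebraic curve.

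In this paper we let $j(E)$ and $j(E')$ vary independently over the integers. In other words, we consider all curves with potentially good reduction at every prime. We prove the following.

\begin{theorem}\label{thm-int}
There is a positive integer $N_0$ such that any two $N_0$-congruent elliptic curves over $\Q$ with integral $j$-invariants are isogenous over $\Q$.
\end{theorem}

One may take for $N_0$ the product of the primes up to $31$, multiplied by a suitable power of $2$. To treat arbitrary levels, and prime levels in particular, we use one further piece of information. This is the sign of the usual invariant $c_6(E)$, which does not depend upon the Weierstrass model.

\begin{theorem}\label{thm-sign}
Consider the pairs $(E,E')$ of elliptic curves over $\Q$, not isomorphic over $\Q$, that satisfy
\begin{equation}\label{hyp}
j(E),\,j(E')\in\Z\setminus\{0\} \quad\mbox{and}\quad c_6(E)\,c_6(E')>0,
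\end{equation}
and are $N$-congruent for at least one $N\geq 7$ with $N\notin\{8,10\}$. Every such pair has
\begin{equation}\label{explicit}
\min\{|j(E)|,|j(E')|\}<\exp(4\cdot 10^7),
\end{equation}
and, up to simultaneous quadratic twist, there are only finitely many such pairs.
\end{theorem}

\noindent From this we deduce the Frey--Mazur conjecture for pairs satisfying (\ref{hyp}).

\begin{corollary}\label{cor-sign}
There is a constant $N_1$ such that, for every $N\geq N_1$, any two $N$-congruent elliptic curves over $\Q$ satisfying (\ref{hyp}) are isogenous over $\Q$. In particular, for $N \geq N_1$, the curves with $j(E)\in\Z\setminus\{0,1728\}$ and with $E[N]$ isomorphic to a given Galois module lie in at most two isogeny classes.
\end{corollary}

Theorem \ref{thm-int} is a special case of a result that holds over every number field and does not require integrality. For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\Q$, and put
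$$
n_v=\frac{[K_v:\Q_v]}{[K:\Q]},\qquad h_v(x)=n_v\log\max\{1,|x|_v\},\qquad h(x)=\sum_v h_v(x).
$$

\begin{theorem}\label{thm-main}
Let $K$ be a number field, let $0<\delta\leq 1$, and let $M$ be a positive integer with
$$
\prod_{p\mid M}\left(1+\frac1p\right)>\frac{4}{\delta^2}.
$$
Let $\mathcal P$ be the set of pairs $(E,E')$ of elliptic curves over $K$ for which there is a place $v$, allowed to depend upon the pair, with
\begin{equation}\label{dominant}
h_v(j(E))\geq\delta\, h(j(E)) \quad\mbox{and}\quad h_v(j(E'))\geq\delta\, h(j(E')).
\end{equation}
\begin{enumerate}
\item[(a)] The points $(j(E),j(E'))$ arising from $M$-congruent pairs in $\mathcal P$ are not Zariski dense in $\mathbb A^2$.
\item[(b)] For each prime $\ell$ there is an integer $k$ such that the curves in every $M\ell^k$-congruent pair in $\mathcal P$ are isogenous over $K$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor-S}
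Given a number field $K$ and a positive integer $s$, there is an integer $N$ with the following property. For every set $S$ of at most $s$ places of $K$ containing the infinite places, the elliptic curves over $K$ with $S$-integral $j$-invariant and with $E[N]$ isomorphic to a given Galois module lie in at most $s$ isogeny classes.
\end{corollary}

Congruent pairs give rational points on the modular diagonal quotient surfaces of Kani and Schanz \cite{KS}, and we prove Theorem \ref{thm-main} by applying Runge's method to these surfaces. The method was developed for modular curves by Bilu and Parent \cite{BP}, and in higher dimension by Levin \cite{Le} and Le Fourn \cite{LF}. The latter results draw upon a boundary with many components, whereas our surfaces have only two. We use instead the many points at which these two components meet. Since the heights of $j(E)$ and $j(E')$ may be of quite different sizes, the degree of our auxiliary function must grow, and we control its vanishing by Thue's Wronskian argument.

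The proof of Theorem \ref{thm-sign} is independent of this, and explicit. As in Kubert and Lang \cite{KL}, differences of $x$-coordinates of torsion points provide solutions to the unit equation. We show that a congruence yields two solutions whose vectors of logarithms are nearly proportional. A similar alignment of torsion points, at places of multiplicative reduction of a function field, is used in \cite{Sa}. We then bound the height of such solutions by a variant of the hypergeometric argument of Beukers and Schlickewei \cite{BS}.

\section{Congruences: two reductions}\label{reductions}

We first dispose of pairs in which one $j$-invariant is bounded, and of pairs moving in a one-parameter family. Twisting both curves by the same quadratic character preserves congruences, isogenies and the sign of $c_6(E)c_6(E')$.

\begin{lemma}\label{small}
Let $C>0$. Up to simultaneous quadratic twist, there are only finitely many pairs $(E,E')$ of elliptic curves over $\Q$ with integral $j$-invariants, $|j(E)|\leq C$ and $j(E)\notin\{0,1728\}$, that are $N$-congruent for some $N\geq 3$.
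\end{lemma}

\begin{proof}
After twisting, we may take $E$ from a fixed finite list. Passing to a divisor of $N$, we may suppose that $N$ is $4$ or an odd prime. We claim that $E'$ has good reduction at every prime $p\geq 11$ at which $E$ does. Shafarevich's theorem \cite[IX.6.1]{Si1} then completes the proof.

If $p\neq N$, then $E'[N]$ is unramified at $p$. As $E'$ has potentially good reduction and $N\geq3$, it has good reduction, by Serre and Tate \cite[\S2]{ST}.

Suppose that $p=N$. Let $F_0$ be the completed maximal unramified extension of $\Q_p$, and let $F/F_0$ be the least extension over which $E'$ has good reduction. This is a Galois extension of degree at most $6$. Its group acts faithfully by automorphisms on the reduction $\widetilde E'$ of $E'$ \cite[\S2]{ST}, and trivially on the reduction of $E$. Since the ramification index is less than $p-1$, a theorem of Raynaud \cite[3.3.6]{Ra} shows that the isomorphism $E[p]\to E'[p]$ extends uniquely to the corresponding finite flat group schemes over the integers of $F$. By uniqueness, the extension is compatible with $\Gal(F/F_0)$. Thus every automorphism $\xi$ of $\widetilde E'$ arising from this group is trivial on the group scheme $\widetilde E'[p]$. As $\deg(\xi-1)\leq 4<p^2$, we have $\xi=1$, and so $F=F_0$.
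\end{proof}

For the second reduction we need the theorem of Cadoret and Tamagawa \cite[Theorem 1.1 and \S5]{CT}, in the following form. Let $\mathcal A$ be an abelian scheme over a smooth geometrically connected curve $U$ over $K$, and let $\Pi$ be the image of $\pi_1(U)$ acting on its $\ell$-adic Tate module. Then, for all but finitely many $u\in U(K)$, the $\ell$-adic Galois image of the fibre $\mathcal A_u$ is an open subgroup of $\Pi$, of index bounded independently of $u$.

\begin{lemma}\label{curve}
Let $K$ be a number field, $\ell$ a prime and $V$ a proper closed subset of $\mathbb A^2_K$. There is an integer $k$ such that any two $\ell^k$-congruent elliptic curves over $K$ with $(j(E),j(E'))\in V(K)$ are isogenous over $K$.
\end{lemma}

\begin{proof}
Write $\Gamma(E,E')\subset\GL_2(\Z_\ell)^2$ for the image of Galois on $T_\ell E\times T_\ell E'$. It suffices to show that these groups fall into finitely many conjugacy classes as $(j(E),j(E'))$ runs through $V(K)$. Indeed, for large $k$, the congruence $\tr g\equiv\tr g' \pmod{\ell^k}$ can then hold for all $(g,g')\in\Gamma(E,E')$ only if it is always an equality, and in that case the curves are isogenous by \cite{Fa}.

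Apart from finitely many points, $V(K)$ is the union of finitely many sets $U(K)$, where $U$ is a smooth geometrically connected curve carrying elliptic schemes $\mathcal E$ and $\mathcal E'$ whose $j$-invariants are the two coordinates. If a coordinate is constant on $U$, we take the corresponding scheme to be constant. If it is not, we remove the points where it equals $0$ or $1728$. Let $\Pi$ be the group attached to $\mathcal E\times\mathcal E'$, and remove also the finitely many exceptional points of the theorem above. Each point left over is treated as a base $U=\operatorname{Spec}K$ in its own right, with $\Pi$ the Galois image of a fixed pair of curves.

In all cases, the geometric automorphism groups of the two fibres give a fixed subgroup $H\subset\GL_2(\Z_\ell)^2$, of order at most $36$ and normalized by $\Pi$. A pair $(E,E')$ above $u\in U(K)$ is a twist of $(\mathcal E_u,\mathcal E'_u)$ by a cocycle with values in $H$, so that
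$$
H\,\Gamma(E,E')=H\,\Gamma(\mathcal E_u,\mathcal E'_u).
$$
Hence $\Gamma(E,E')$ is an open subgroup of bounded index in $H\Pi$. The compact $\ell$-adic Lie group $H\Pi$ is topologically finitely generated, so it has only finitely many such subgroups.
\end{proof}

\section{Congruences: torsion points at the real place}\label{torsion}

In this section, $E$ is an elliptic curve over $\Q$ with $j(E)\in\Z$ and $|j(E)|\geq 10^4$. Inverting $j=q^{-1}+744+\cdots$, we obtain a real number $q$ with $0<|q|<1/100$ and an isomorphism $E(\C)\simeq\C^*/q^{\Z}$, which we fix. We have
\begin{equation}\label{y}
y:=-\log|q|\geq\log|j(E)|-1 .
\end{equation}
If $P\in E(\C)$ corresponds to $u\in\C^*$, we set
$$
t(P)=\frac{\log|u|}{\log|q|}\in\R/\Z .
$$
Then $t$ maps $E[n]$ onto $\frac1n\Z/\Z$, with kernel the group $\mu_n$ of $n$th roots of unity. For a second such curve $E'$ we write $q'$, $y'$ and $t'$.

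\begin{lemma}\label{align}
Suppose that $E$ and $E'$ are $N$-congruent and that $c_6(E)c_6(E')>0$. Put $n=N/\gcd(2,N)$. Then there is an isomorphism of Galois modules $\psi:E[n]\to E'[n]$ with $t'(\psi P)=t(P)$ for all $P\in E[n]$.
\end{lemma}

\begin{proof}
Over $\R$, the curve $E$ is isomorphic either to the Tate curve with parameter $q$, which has $c_6=-1+504q+\cdots<0$, or to its twist by $-1$, which has $c_6>0$. Complex conjugation $\sigma_\infty$ therefore acts on $\C^*/q^\Z$ by $u\mapsto\overline u^{\,\varepsilon}$, where $\varepsilon=-\operatorname{sign}c_6(E)$. The same $\varepsilon$ serves for $E'$.

The map $\sigma_\infty-\varepsilon$ sends $u$ to $(\overline u/u)^\varepsilon$, and hence
$$
\mu_n=\mu_N^2\subset(\sigma_\infty-\varepsilon)E[N]\subset\mu_N .
$$
Thus $\mu_n$ is the only subgroup of order $n$ in $(\sigma_\infty-\varepsilon)E[N]$, and an $N$-congruence must carry $\mu_n$ to $\mu_n$. Its restriction $\psi$ to $E[n]$ then satisfies $t'\circ\psi=kt$ for some $k\in(\Z/n\Z)^*$. We replace $\psi$ by $k^{-1}\psi$.
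\end{proof}

By a \emph{triple} over a number field $L$ we will mean a vector $a=(a_1,a_2,a_3)\in(L^*)^3$ with $a_1+a_2+a_3=0$. For each place $w$ of $L$, define
$$
\|a\|_w=\max_i|a_i|_w,\qquad d_{i,w}(a)=\log\frac{\|a\|_w}{|a_i|_w},
$$
and let $h(a)=\sum_wn_w\log\|a\|_w$. By the product formula,
\begin{equation}\label{depth}
\sum_w n_w\,d_{i,w}(a)=h(a)\qquad(i=1,2,3).
\end{equation}

Let $n\geq6$, and let $\mathcal T$ be the set of points of exact order $n$ on $E$. We consider the two \emph{patterns}
$$
(k_1,k_2,k_3)=(1,2,3)\quad\mbox{and}\quad(k_1,k_2,k_3)=(1,3,4),
$$
omitting the second when $n=7$. None of the integers $k_i$, or $k_i\pm k_l$ with $i\neq l$, is then divisible by $n$. For a given pattern and $P\in\mathcal T$, we obtain a triple
$$
a(P)=\big(x(k_2P)-x(k_3P),\ x(k_3P)-x(k_1P),\ x(k_1P)-x(k_2P)\big),
$$
where $x$ is the coordinate on a Weierstrass model over $\Q$. With $\|t\|$ denoting the distance from $t$ to the nearest integer, put
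$$
g_i(t)=\min_{l\neq i}\|k_lt\|-\min_l\|k_lt\| .
$$

Fix a finite Galois extension $L\subset\C$ of $\Q$ over which $E[n]$ is rational and $E$ has good reduction everywhere. For each infinite place $w$, choose $\sigma_w\in\Gal(L/\Q)$ with $|\alpha|_w=|\sigma_w\alpha|$ for all $\alpha \in L$. Set $g_{i,w}(P)=g_i(t(\sigma_wP))$ if $w$ is infinite, and $g_{i,w}(P)=0$ if $w$ is finite. The next estimate is uniform in both $E$ and $n$.

\begin{lemma}\label{mean}
For each pattern, the mean value over $P\in\mathcal T$ of
$$
D(P)=\sum_wn_w\sum_{i=1}^3\big|\,d_{i,w}(a(P))-y\,g_{i,w}(P)\big|
$$
is at most $216$.
\end{lemma}

\begin{proof}
Let $\lambda_w$ be the N\'eron local height, normalized as in \cite[Chapter VI]{Si2}. Then $\sum_wn_w\lambda_w(R)=0$ for each nonzero torsion point $R$. Let $B$ be the function of period $1$ equal to $t^2-t+1/6$ on $[0,1]$, and put
$$
e_w(R)=\begin{cases}\lambda_w(R)&\mbox{if $w$ is finite,}\\ \lambda_w(R)-\frac y2B(t(\sigma_wR))&\mbox{if $w$ is infinite.}\end{cases}
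$$
We claim that, for each divisor $m\geq2$ of $n$,
\begin{equation}\label{claim}
\mbox{the mean of }\ \sum_wn_w|e_w(R)|\ \mbox{ over points $R$ of exact order $m$ is at most } 3 .
\end{equation}

At a finite place, $\lambda_w(R)=\frac12\log\max\{1,|x(R)|_w\}$ on a model with good reduction. By \cite[IV.6.1]{Si1}, this vanishes unless $m$ is a power of the prime $p$ below $w$, and it is then at most $(\log p)/(p-1)$. The finite places thus contribute between $0$ and $1$.

At an infinite place, represent one of $\pm\sigma_wR$ by $u$ with $|q|^{1/2}\leq|u|\leq1$. By \cite[VI.3.4]{Si2},
$$
e_w(R)=-\log|1-u|-\sum_{k\geq1}\log\left|(1-q^ku)(1-q^k/u)\right|\geq-\log2-\frac{|q|+|q|^{1/2}}{1-|q|}>-1,
$$
and so $|e_w(R)|\leq e_w(R)+2$. The sum of $B(t(R))$ over all of $E[m']$ equals $1/6$ for every $m'\geq1$. By M\"obius inversion, its sum over the Galois-stable set of points of exact order $m$ is zero. The mean of $\sum_{w\mid\infty}n_we_w(R)$ therefore equals that of
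$$
\sum_{w\mid\infty}n_w\lambda_w(R)=-\sum_{w\nmid\infty}n_w\lambda_w(R)\leq0 .
$$
Hence the infinite places contribute at most $2$ on average, which proves (\ref{claim}).

If $R$, $S$ and $R\pm S$ are nonzero, the quasi-parallelogram law \cite[VI.3.3 and Exercise 6.3]{Si2} reads
$$
\log|x(R)-x(S)|_w=\tfrac16\log|\Delta|_w+2\lambda_w(R)+2\lambda_w(S)-\lambda_w(R+S)-\lambda_w(R-S),
$$
where $\Delta$ is the discriminant of the model. We also have the identity
$$
B(\alpha)+B(\beta)-\tfrac12B(\alpha+\beta)-\tfrac12B(\alpha-\beta)=\tfrac16-\min\{\|\alpha\|,\|\beta\|\},
$$
which it is enough to check for $0\leq\alpha\leq\beta\leq1/2$. Together, these give
$$
\log|a_i(P)|_w=C_w(P)-y\,g_{i,w}(P)+r_{i,w}(P),
$$
where $C_w(P)$ does not depend on $i$, and $r_{i,w}(P)$ is a combination of four values $e_w(kP)$ with coefficients $2,2,-1,-1$. As $P$ runs through $\mathcal T$, the point $kP$ runs equally often through each point of exact order $n/\gcd(n,k)$. By (\ref{claim}), the mean of $\sum_wn_w|r_{i,w}(P)|$ is thus at most $18$. Finally, since $\min_ig_{i,w}(P)=0$,
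$$
\big|\,d_{i,w}(a(P))-y\,g_{i,w}(P)\big|\leq|r_{i,w}(P)|+\max_l|r_{l,w}(P)| .
$$
The mean of $D(P)$ is therefore at most $4\cdot3\cdot18=216$.
\end{proof}

\section{Pad\'e approximants and the unit equation}\label{pade}

We will show that two triples of large height cannot have nearly proportional vectors $(d_{i,w})$, unless the triples are themselves proportional. The argument follows that of Beukers and Schlickewei \cite{BS}, arranged here to allow any real constant of proportionality.

\begin{lemma}\label{pade-lemma}
Let $a$ and $b$ be non-proportional triples over a number field, and let $m$ be a positive integer. Put $r=0$ if $m=1$, and $r=\lceil m/2\rceil$ if $m\geq2$. Then
$$
\sum_wn_w\sum_{i=1}^3\min\{m\,d_{i,w}(a),\,d_{i,w}(b)\}\leq(m+r)\,h(a)+h(b)+m\log16+\log8 .
$$
\end{lemma}

\begin{proof}
Let $\epsilon_w$ be $1$ for infinite $w$ and $0$ for finite $w$. We first find a vector $c=(c_1,c_2,c_3)$ with sum zero, not a multiple of $b$, such that
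\begin{equation}\label{cbound}
|c_i|_w\leq16^{m\epsilon_w}\,|a_i|_w^m\,\|a\|_w^r\qquad\mbox{for all $i$ and $w$.}
\end{equation}
If $m=1$, we take $c=a$. If $m\geq2$, then $r<m\leq2r$, and for $s\in\{r-1,r\}$ we set
$$
P_s(X)=\sum_{k=0}^r\binom{s+m}k\binom{r+s-k}sX^k,\qquad Q_s(X)=\sum_{k=0}^s\binom{r-m}k\binom{r+s-k}rX^k .
$$
These are the classical Pad\'e approximants to $(1+X)^m$; compare \cite{Beu} and \cite[\S4]{BeSc} for the exponent $1/2$. The Pfaff--Saalsch\"utz identity
$$
\sum_{i=0}^k\binom m{k-i}\binom{r-m}i\binom{r+s-i}r=\binom{s+m}k\binom{r+s-k}s\qquad(0\leq k\leq r+s)
$$
shows that $(1+X)^mQ_s-P_s$ is divisible by $X^{r+s+1}$. In particular,
$$
X^mR_s(X)+P_s(X)-(1+X)^mQ_s(X)=0
$$
with $R_s\in\Z[X]$ of degree at most $r$. The sum of the absolute values of the coefficients is at most $2^{m+3r}$ for $P_s$ and at most $2^{m+2r}$ for $Q_s$. It is at most $2^{2m+2r}$ for $R_s$, whose coefficients are among those of $(1+X)^mQ_s$. All three bounds are at most $16^m$. Evaluating at $X=a_1/a_2$, we see that the two vectors
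$$
\big(a_1^ma_2^r\,R_s(X),\ a_2^{m+r}P_s(X),\ -(-a_3)^ma_2^r\,Q_s(X)\big),\qquad s\in\{r-1,r\},
$$
have sum zero and satisfy (\ref{cbound}). The polynomial $P_rQ_{r-1}-P_{r-1}Q_r$ has degree at most $2r$ and is divisible by $X^{2r}$, so it equals
$$
-\binom{r+m-1}r\binom{r-m}rX^{2r}.
$$
This is nonzero because $r<m$. The two vectors are therefore linearly independent, and we take for $c$ one that is not a multiple of $b$.

As $b$ and $c$ both have sum zero,
$$
\Lambda=c_1b_2-c_2b_1=c_2b_3-c_3b_2=c_3b_1-c_1b_3\neq0 .
$$
For each $i$ we thus have $|\Lambda|_w\leq2^{\epsilon_w}\max\{|c_i|_w\|b\|_w,\,|b_i|_w\|c\|_w\}$. Writing $\theta_{i,w}=\min\{m\,d_{i,w}(a),d_{i,w}(b)\}$, we deduce from (\ref{cbound}) that
$$
\log|\Lambda|_w\leq\epsilon_w\log(2\cdot16^m)+(m+r)\log\|a\|_w+\log\|b\|_w-\max_i\theta_{i,w}.
$$
Since $b_1+b_2+b_3=0$, at most one index $i$ has $d_{i,w}(b)>\epsilon_w\log2$. Hence $\sum_i\theta_{i,w}\leq\max_i\theta_{i,w}+\epsilon_w\log4$. The lemma now follows from the product formula for $\Lambda$.
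\end{proof}

\begin{proposition}\label{gap}
Let $a$ and $b$ be non-proportional triples over a number field, and let $\rho\geq1$ be real. Then
$$
h(a)\leq20\,\Theta+84,\qquad\mbox{where}\quad\Theta=\sum_wn_w\sum_{i=1}^3\big|\,d_{i,w}(a)-\rho^{-1}d_{i,w}(b)\big| .
$$
\end{proposition}

\begin{proof}
Apply Lemma \ref{pade-lemma} with the integer $m$ for which $m-\frac14\leq\rho<m+\frac34$. By (\ref{depth}), the left side of the inequality there is at least $3\min\{m,\rho\}\,h(a)-\rho\Theta$, while $h(b)\leq\rho\,h(a)+\rho\Theta/3$. Since $m\leq5\rho/4$, we obtain
$$
\kappa\,h(a)\leq\tfrac43\rho\,\Theta+5.6\,\rho,\qquad\mbox{where}\quad\kappa=3\min\{m,\rho\}-m-r-\rho .
$$
Now
$$
\kappa=\min\{2m-r-\rho,\ 2\rho-m-r\}\geq m-r-\tfrac34 .
$$
The last quantity is $1/4$ for $m\leq3$, and is at least $m/2-5/4$ for $m\geq4$. In either case $\kappa\geq(m+\frac34)/15\geq\rho/15$, and the result follows.
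\end{proof}

\section{Proof of Theorem \ref{thm-sign}}

By Lemma \ref{small}, it is enough to prove (\ref{explicit}); note that $c_6\neq0$ excludes $j=1728$. We may suppose that both $j$-invariants are at least $10^4$ in absolute value, and that $y\leq y'$. The conditions on $N$ give $n=N/\gcd(2,N)\geq6$. Take $\psi$ from Lemma \ref{align}, and use the same field $L$ and the same elements $\sigma_w$ for both curves.

Fix a pattern. For $P\in\mathcal T$, let $b(P)$ be the triple attached to the point $\psi P$ of $E'$, and let $D'(P)$ be the corresponding quantity in Lemma \ref{mean}. Call $P$ \emph{bad} for this pattern if $a(P)$ and $b(P)$ are not proportional. By Lemma \ref{align}, the numbers $g_{i,w}$ are the same for $P$ and for $\psi P$. With $\rho=y'/y$, the quantity $\Theta$ of Proposition \ref{gap} is therefore at most $D(P)+D'(P)$. Putting $g=g_1+g_2+g_3$, we find for bad $P$ that
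$$
y\sum_{w\mid\infty}n_w\,g(t(\sigma_wP))\leq3h(a(P))+D(P)\leq61D(P)+60D'(P)+252 .
$$
The bad points form a Galois-stable set. Summing over them and applying Lemma \ref{mean}, we obtain
$$
y\sum_{P\ \mathrm{bad}}g(t(P))\leq(121\cdot216+252)\,|\mathcal T|\leq26388\,n^2 .
$$

The value $g(t)$ is the difference between the two smallest of the numbers $\|k_lt\|$. For both patterns, $g(t)\geq\|t\|$ whenever $\|t\|\leq1/6$. So, if $\mathcal B$ is the set of $P\in\mathcal T$ with $0<\|t(P)\|\leq1/6$ that are bad for at least one pattern, then
\begin{equation}\label{upper}
y\sum_{P\in\mathcal B}\|t(P)\|\leq52776\,n^2 .
\end{equation}
It remains to show that $\mathcal B$ is large.

Suppose that $P\in\mathcal T$ is bad for no pattern. Then the two ratios
\begin{equation}\label{ratios}
\frac{x(2P)-x(P)}{x(3P)-x(P)}\quad\mbox{and}\quad\frac{x(4P)-x(P)}{x(3P)-x(P)}
\end{equation}
take the same values for $(E,P)$ as for $(E',\psi P)$. (When $n=7$, the second ratio is $1$ for both.) These ratios do not depend on the Weierstrass model. In Tate normal form
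$$
Y^2+(1-\gamma)XY-\beta Y=X^3-\beta X^2,\qquad P=(0,0),
$$
we have $x(2P)=\beta$, $x(3P)=\gamma$ and $x(4P)=\tau(\tau-1)$, where $\tau=\beta/\gamma\notin\{0,1\}$. The ratios (\ref{ratios}) are then $\tau$ and $\tau(\tau-1)/\gamma$, and they determine $\beta$ and $\gamma$. Hence there is an isomorphism $E\to E'$ over $\overline\Q$ taking $P$ to $\psi P$. If $j(E)\neq j(E')$, it follows that every $P\in\mathcal T$ is bad for some pattern.

If $j(E)=j(E')$, then $E'$ is a nontrivial quadratic twist of $E$. The isomorphisms over $\overline\Q$ are $\pm\iota$, where we may choose the sign so that $t'\circ\iota=t$. The automorphism $\alpha=\iota^{-1}\psi$ of $E[n]$ preserves $t$. It therefore acts trivially on $E[n]/\mu_n$, and by some scalar $\nu$ on $\mu_n$. An element of Galois that sends $\iota$ to $-\iota$ conjugates $\alpha$ to $-\alpha$, so that
$$
2(1+\nu)\equiv2\tr\alpha\equiv0\pmod n .
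$$
Consequently, the points of $\mu_n$ fixed by $\alpha$ are killed by $4$. A point $P \in \mathcal T$ with $0<\|t(P)\|\leq1/6$ that is not in $\mathcal B$ has $\alpha P=\pm P$, and the sign is $+$ because $2t(P)\neq0$. Two such points with the same value of $t$ differ by a point of $\mu_n$ fixed by $\alpha$. In all cases, then, for each value of $t$ with $0<\|t\|\leq1/6$, at most four points of $\mathcal T$ lie outside $\mathcal B$.

Put $A=\lfloor n/6\rfloor$, so that $A \geq n/11$. For $1\leq k\leq A$ and either choice of sign, the number of $P\in\mathcal T$ with $t(P)=\pm k/n$ is
$$
n\prod_{p\mid\gcd(k,n)}\left(1-\frac1p\right)\geq\frac{n\varphi(k)}k\geq6 .
$$
At least a third of these points lie in $\mathcal B$. Now $2\sum_{k\leq A}\varphi(k)$ is at least the number of coprime pairs in $[1,A]^2$, which is at least $A^2(1-\sum_pp^{-2})>A^2/2$. Thus
$$
\sum_{P\in\mathcal B}\|t(P)\|\geq\frac23\sum_{k\leq A}\varphi(k)\geq\frac{A^2}6\geq\frac{n^2}{726}.
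$$
Comparing this with (\ref{upper}) gives $y\leq726\cdot52776<3.9\cdot10^7$, and (\ref{explicit}) follows from (\ref{y}). This proves Theorem \ref{thm-sign}.

To deduce Corollary \ref{cor-sign}, we need only bound $N$ for each of finitely many non-isogenous pairs. For such a pair, the theorems of Faltings and Chebotarev provide two primes $p$ of good reduction at which the traces of Frobenius differ. For each of them, the part of $N$ prime to $p$ divides $a_p(E)-a_p(E')$. Hence $N$ is bounded.

\section{Proof of Theorem \ref{thm-main}}

Part (b) follows from part (a) and Lemma \ref{curve}, so we prove part (a). Write $\eta=\prod_{p\mid M}(1+1/p)$, and let $\zeta$ be a primitive $M$th root of unity.

\subsection{The surface}

We use the following standard facts, for which see \cite{KM}. Let $\mathcal Y=\operatorname{Spec}\mathcal R$ be the moduli scheme over $\Q$ of elliptic curves with a basis of the $M$-torsion. The Weil pairing makes $\mathcal Y$ a smooth geometrically irreducible curve over $\Q(\zeta)$. The map $j:\mathcal Y\to\mathbb A^1_\Q$ is a finite Galois cover with group $G=\GL_2(\Z/M\Z)/\{\pm1\}$, \'etale away from $0$ and $1728$. The Tate curve with parameter $q=s^M$ and basis $(\zeta,s)$ attaches to each $f\in\mathcal R$ an expansion in $\Z[\zeta]((s))\otimes\Q$. This converges for $0<|s|<1$ in every complex or $p$-adic embedding.

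The surface $\mathcal Y\times_\Q\mathcal Y$ has $\varphi(M)$ irreducible components, distinguished by the relation between the two Weil pairings. Each is stable under the diagonal action of $G$. Their quotients by $G$ are the components of $\operatorname{Spec}(\mathcal R\otimes\mathcal R)^G$, and each of these is a finite cover of the $(j,j')$-plane of degree
\begin{equation}\label{degree}
n=\frac{|G|}{\varphi(M)}=\frac12M^2\varphi(M)\,\eta .
\end{equation}
Given an $M$-congruence $\psi:E[M]\to E'[M]$ over $K$, a basis of $E[M]$ and its image under $\psi$ define a point $(z,z')\in(\mathcal Y\times\mathcal Y)(\overline K)$. Each conjugate of $(z,z')$ over $K$ is a translate by the diagonal action of $G$. So $(z,z')$ gives a $K$-rational point on one of these covers.

Suppose that part (a) is false. Enumerating the nonzero polynomials in $\Q[X,Y]$, we find a sequence of $M$-congruent pairs in $\mathcal P$, with $j$-invariants $(x,y)$, such that each of these polynomials vanishes at only finitely many terms. We suppress the index of the sequence, and pass to subsequences freely. By Northcott's theorem, $h(x)$ and $h(y)$ tend to infinity. By (\ref{dominant}), so do $|x|_v$ and $|y|_v$. By symmetry we may suppose that $h(x)\leq h(y)$, and we may also suppose that all our points lie on the same component $Z$.

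For each term, embed $\overline K$ in the completion $\C_v$ of an algebraic closure of $K_v$. Over $\C_v$, our curves are Tate curves with parameters $s_0^M$ and $s_0'^{\,M}$, asymptotic to $1/x$ and $1/y$. The points $z$ and $z'$ are the translates, by some $\gamma,\gamma'\in G$, of the corresponding points of $\mathcal Y(\C_v)$. We may suppose that $\gamma$ and $\gamma'$ are the same for all terms. For $F\in\mathcal R\otimes\mathcal R$, let $F^*(s,s')$ be the expansion of $F\circ(\gamma,\gamma')$, so that $F(z,z')=F^*(s_0,s_0')$.

Choose $\omega_1,\dots,\omega_n\in(\mathcal R\otimes\mathcal R)^G$ whose restrictions to $Z$ are linearly independent over $\Q(j,j')$. After multiplication by an integer, each $\omega_i$ is a sum of products $f\otimes f'$, with $f$ and $f'$ taken from a finite set $\mathcal F\subset\mathcal R$ having the following two properties, for some positive integer $c$.
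\begin{enumerate}
\item[(i)] Each $G$-translate of each $f\in\mathcal F$ has its expansion in $s^{-Mc}\,\Z[\zeta][[s]]$.
\item[(ii)] Each $f\in\mathcal F$ is integral over $\Z[j]$, and the coefficients of its minimal polynomial have degree at most $c$ in $j$.
\end{enumerate}

\subsection{An auxiliary function}

Since $\eta>4/\delta^2$, we can fix $\theta$ with $2/\delta<\theta<\sqrt\eta$, and then a positive integer $B$ with
\begin{equation}\label{B}
\left(\theta+\frac2B\right)^2<\eta\quad\mbox{and}\quad\theta\delta\left(1-\frac1B\right)>2+\frac{2c}B .
\end{equation}
From now on, $C$ denotes various positive constants. They may depend on all the choices made so far, but not on the term of the sequence. Put
$$
A=\left\lfloor\frac{B\,h(y)}{h(x)}\right\rfloor\geq B .
$$
We look for integers $p_{abi}$, not all zero, such that
$$
F=\sum_{0\leq a<A}\ \sum_{0\leq b<B}\ \sum_{i=1}^np_{abi}\,j^aj'^{\,b}\omega_i
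$$
has an expansion
\begin{equation}\label{expansion}
F^*(s,s')=s^{-M(A+c)}s'^{\,-M(B+c)}\sum_{k,l\geq0}\alpha_{kl}\,s^ks'^{\,l}
\end{equation}
in which
\begin{equation}\label{vanish}
\alpha_{kl}=0\quad\mbox{whenever}\quad\frac k{MA}+\frac l{MB}<\theta .
\end{equation}
There are at most $\frac12M^2AB(\theta+2/B)^2$ pairs $(k,l)$ in (\ref{vanish}). Since $\alpha_{kl}\in\Z[\zeta]$, each gives $\varphi(M)$ linear equations over $\Z$. There are $nAB$ unknowns, so by (\ref{degree}) and (\ref{B}) the ratio of equations to unknowns is at most the constant $(\theta+2/B)^2/\eta<1$. Cauchy's inequality on $|s|=|s'|=1/2$, applied in every complex embedding of $\Q(\zeta)$, bounds the coefficients of the equations by $e^{CA}$. Siegel's lemma therefore provides a solution, which we choose to depend only on $A$, with
\begin{equation}\label{sizes}
|p_{abi}|\leq e^{CA}\quad\mbox{and hence}\quad|\alpha_{kl}|\leq e^{CA}\,2^{k+l}
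\end{equation}
in every complex embedding.

\subsection{The order of vanishing}

The function $F$ is nonzero on $Z$ and integral over $\Z[j,j']$. Its norm from $Z$ to the plane is thus a nonzero polynomial $\mathcal N\in\Z[X,Y]$. The norm is a fixed form of degree $n$, over $\Q[j,j']$, in the coefficients of $\omega_1,\dots,\omega_n$. Hence $\deg_X\mathcal N\leq CA$, $\deg_Y\mathcal N\leq C$, and the coefficients of $\mathcal N$ are at most $e^{CA}$ in absolute value. Let $m_0$ be the order of vanishing of $\mathcal N(X,y)$ at $X=x$. We claim that, along a subsequence, $m_0$ is finite and
\begin{equation}\label{order}
m_0/A\to0 .
\end{equation}

If $A$ is constant along a subsequence, then so is $\mathcal N$, and $m_0=0$ for all but finitely many terms. Suppose then that $A\to\infty$. We will use the fact that, if a nonzero polynomial in $\Z[X]$ has a root $\xi$ of multiplicity $m$, then $m\,h(\xi)$ is at most the logarithm of its Mahler measure.

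If $\mathcal N(X,y)$ were identically zero, this fact, applied to a nonzero coefficient of some power of $X$, would give $h(y)\leq CA\leq CB\,h(y)/h(x)$. This is impossible once $h(x)$ is large. Next, among the coefficients of the powers of $Y$ in $\mathcal N$, choose a maximal linearly independent set $\mathcal N_1,\dots,\mathcal N_r\in\Z[X]$. We have $r\leq C$, and $\mathcal N(X,y)$ is a nontrivial linear combination of these polynomials. Their Wronskian is thus a nonzero element of $\Z[X]$ that vanishes at $x$ to order at least $m_0-r+1$. Its Mahler measure is at most $e^{CA}$. It follows that $m_0\leq C+CA/h(x)$, which proves (\ref{order}).

We may suppose that $x\notin\{0,1728\}$. The point $z$ then lifts uniquely to a point $z(T)\in\mathcal Y(\overline K[[T]])$ with $j$-invariant $x+T$. If an element of $\Gal(\overline K/K)$ moves $(z,z')$ to $(gz,gz')$, with $g\in G$, then by uniqueness it moves $z(T)$ to $gz(T)$. As $F$ is invariant under $G$, we conclude that
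$$
F(z(T),z')\in K[[T]].
$$
Since $F$ divides its norm in the coordinate ring of $Z$, this series divides $\mathcal N(x+T,y)$. We may therefore write
$$
F(z(T),z')=\Lambda\,T^m+\cdots,\qquad\Lambda\in K^*,\quad m\leq m_0 .
$$
By (\ref{order}), we may suppose that $m\leq A$.

\subsection{Bounds for $|\Lambda|_w$}

Extend each place $w$ of $K$ to $\overline K$. Put $X_w=\max\{1,|x|_w\}$ and $Y_w=\max\{1,|y|_w\}$, and again let $\epsilon_w$ be $1$ for infinite $w$ and $0$ for finite $w$.

Let $f\in\mathcal F$, and write $f(z(T))=\sum_kf_kT^k$. By (ii),
$$
|f_0|_w\leq e^{C\epsilon_w}X_w^c\quad\mbox{and}\quad|f(z')|_w\leq e^{C\epsilon_w}Y_w^c .
$$
Let $\Phi(j,U)$ be the minimal polynomial of $f$, and let $\mathcal D(j)$ be its discriminant. We may suppose that $\mathcal D(x)\neq0$. The coefficients of $\Phi(x+T,f_0+U)$ have absolute value at most $(e^{\epsilon_w}X_w)^C$, and the coefficient of $U$ has absolute value at least $|\mathcal D(x)|_w(e^{\epsilon_w}X_w)^{-C}$. Divide by the latter coefficient and solve for $U$ recursively, as in the local Eisenstein theorem \cite[\S11.4]{BG}. For $k\geq1$, this expresses $f_k$ as a universal polynomial over $\Z$ in the resulting coefficients, of degree at most $2k-1$ and length at most $C^k$. Hence
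$$
|f_k|_w\leq\left(\frac{(e^{\epsilon_w}X_w)^C}{|\mathcal D(x)|_w}\right)^{2k}\qquad(k\geq1).
$$
For $C$ large, the fraction here is at least $1$. Let $\rho_w$ be the product of its squares over all $f\in\mathcal F$. By the product formula, $\sum_wn_w\log\rho_w\leq C\,h(x)$. Expanding $F$ and using (\ref{sizes}), we obtain, at every place $w$,
\begin{equation}\label{trivial}
|\Lambda|_w\leq e^{CA\epsilon_w}\,X_w^{A+c}\,Y_w^{B+c}\,\rho_w^m .
\end{equation}

At the place $v$, we claim the stronger bound
\begin{equation}\label{strong}
|\Lambda|_v\leq e^{CA}\,X_v^{A+c}\,Y_v^{B+c}\,\max\{X_v^{-A},Y_v^{-B}\}^{\theta}.
\end{equation}
To prove it, let $q(j)=j^{-1}+744j^{-2}+\cdots\in\Z[[j^{-1}]]$ be the inverse of the $q$-expansion of $j$, and put
$$
s(T)=s_0\left(\frac{q(x+T)}{q(x)}\right)^{1/M}.
$$
By the uniqueness of the lift, $F(z(T),z')=F^*(s(T),s_0')$.

Suppose that $v$ is finite. Then $|s_0|_v^M=1/X_v$, $|s_0'|_v^M=1/Y_v$ and $|\alpha_{kl}|_v\leq1$. The series $q(x+T)/q(x)$ has constant term $1$ and $v$-integral coefficients. Since $M^{2i}\binom{a/M}i\in\Z$ for every integer $a$, the coefficient of $T^m$ in $(s(T)/s_0)^a$ has absolute value at most $M^{2m}$. Inequality (\ref{strong}) now follows term by term from (\ref{expansion}) and (\ref{vanish}).

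Suppose that $v$ is infinite. Once $X_v$ and $Y_v$ are large, $s(T)$ is holomorphic on $|T|\leq1$, and both $X_v|s(T)|^M$ and $Y_v|s_0'|^M$ lie between $1/2$ and $2$ there. By (\ref{vanish}) and (\ref{sizes}), the sum in (\ref{expansion}) has absolute value at most
$$
4e^{CA}\max_{\frac k{MA}+\frac l{MB}\geq\theta}\,(4|s(T)|)^k(4|s_0'|)^l\leq e^{CA}\max\{X_v^{-A},Y_v^{-B}\}^\theta ,
$$
after enlarging $C$. Cauchy's inequality on $|T|=1$ then gives (\ref{strong}).

We now apply the product formula to $\Lambda$, using (\ref{strong}) at $v$ and (\ref{trivial}) elsewhere. By (\ref{dominant}), and since $A\,h(x)\leq B\,h(y)$, we find that
$$
\theta\delta A\,h(x)\leq(A+c)\,h(x)+(B+c)\,h(y)+CA+Cm\,h(x).
$$
Divide by $B\,h(y)$, and recall that
$$
1-\frac1B\leq\frac{A\,h(x)}{B\,h(y)}\leq1 .
$$
The contributions of the last two terms tend to zero, because $h(x)\to\infty$ and $m/A\to0$. We conclude that $\theta\delta(1-1/B)\leq2+2c/B$, contrary to (\ref{B}). This proves Theorem \ref{thm-main}.

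\section{Proof of Theorem \ref{thm-int}}

If $j\in\Z$, then $h(j)=h_\infty(j)$. Any two curves over $\Q$ with integral $j$-invariants therefore satisfy (\ref{dominant}) with $\delta=1$. Since
$$
\prod_{p\leq31}\left(1+\frac1p\right)=\frac{802632499200}{200560490130}>4,
$$
Theorem \ref{thm-int} follows from part (b) of Theorem \ref{thm-main}, with $M=\prod_{p\leq31}p$ and $\ell=2$. The same proof applies over any imaginary quadratic field.

For Corollary \ref{cor-S}, take $\delta=1/s$. A suitable $M$ exists because $\prod_p(1+1/p)$ diverges, and we let $N=M2^k$ be as in part (b). For each $S$-integer $j$ there is a place $v\in S$ with $h_v(j)\geq\delta\,h(j)$. Among any $s+1$ curves with $S$-integral $j$-invariants and isomorphic $N$-torsion, two share such a place, and these two are isogenous.

\section{Concluding remarks}

We have not proved the Frey--Mazur conjecture in general. Both of our arguments need a place at which the two curves are close to a cusp at the same time, and they say nothing when the heights of $j(E)$ and $j(E')$ come from different places. The exponent $k$ in Theorem \ref{thm-main} is also ineffective, since the theorem of Cadoret and Tamagawa rests on the Mordell conjecture.

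Even for integral $j$-invariants, we cannot remove the sign condition from Corollary \ref{cor-sign} at prime levels. Suppose that the mod $p$ representation of $E/\Q$ has image in the normalizer of a non-split Cartan subgroup, with $p$ odd. Then $E$ is $p$-congruent to its twist by an imaginary quadratic field (see \cite[\S2]{CF}). This twist reverses the sign of $c_6$, and it is not isogenous to $E$ over $\Q$ unless $E$ has complex multiplication. Removing the sign condition would therefore show that, for all large $p$, every integral point of $X_{\mathrm{ns}}^+(p)$ has complex multiplication. This case of Serre's uniformity question has been verified for $11\leq p\leq97$ by Bajolet, Bilu and Matschke \cite{BBM}, and to our knowledge it remains open.

\end{document}
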